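\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Bilinear Hilbert transforms with two singular lines]
{$L^{p}$ estimates for bi-parameter bilinear Hilbert transforms with two singular lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
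Muscalu, Pipher, Tao and Thiele showed that the tensor square of the bilinear Hilbert transform is unbounded. Its truncation to $1/R<|s|,|t|<R$ has norm of order $\log R$. Dai and Lu restored boundedness by assuming enough decay of the symbol to sum one of the two families of scales absolutely.

We determine, in the local $L^2$ range and up to a power of $\log N$, the best bound for bilinear multipliers that are singular along a non-degenerate line in each parameter and carry arbitrary weights on $N$ pairs of scales (Theorem 1.3). If the two lines coincide, the bound is the largest total weight on an antidiagonal of scales, so the known counterexample is essentially the only one. If the lines differ, that obstruction disappears. In particular, the truncated double bilinear Hilbert transform with two different slopes has norm $O((\log\log R)^{C})$, and its single-scale pieces are summable to every power greater than one (Theorem 1.4). The proof uses the quasi-polynomial Bogolyubov--Ruzsa lemma of Sanders.
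\end{abstract}
\maketitle
{\small {\bf Keywords:} Double bilinear Hilbert transform; bi-parameter time-frequency analysis; Freiman's theorem.}

\section{Introduction}

The bilinear Hilbert transform with slope $a\neq0,-1$ is the operator
\[
 BHT_a(f_1,f_2)(x):=p.v.\int_{\R}f_1(x-t)f_2(x+at)\frac{dt}{t}.
\]
Its symbol is singular on the line $\{\xi_1=a\xi_2\}$. Lines of this form, with $a\ne0,-1$, are called \emph{non-degenerate}. The basic estimate is due to M. Lacey and C. Thiele for $BHT_a$, and to J. Gilbert and A. Nahmod and to C. Muscalu, T. Tao and C. Thiele for general symbols.

\begin{thm}[\cite{LT1,LT2,GN,MTT}]\label{LT}
Let $\Gamma$ be a non-degenerate line and let $|\partial^\alpha m(\xi)|\lesssim\dist(\xi,\Gamma)^{-|\alpha|}$ for sufficiently many $\alpha$. Then the bilinear multiplier with symbol $m$ maps $L^{p_1}(\R)\times L^{p_2}(\R)$ into $L^p(\R)$ whenever $1<p_1,p_2\le\infty$, $\frac1p=\frac1{p_1}+\frac1{p_2}$ and $\frac23<p<\infty$.
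\end{thm}

The one-parameter theory has since reached the two-dimensional bilinear Hilbert transform \cite{DT} and, recently, the triangular and trilinear Hilbert transforms \cite{O1,O2}. For the last two operators the growth of truncations had been studied in \cite{T,Z,DKT}.

Much less is known with two parameters. Write $e(t):=e^{2\pi it}$ and consider
\[
 T_m(f_1,f_2)(x,y):=\int_{\R^4}m(\xi,\eta)\hat f_1(\xi_1,\eta_1)\hat f_2(\xi_2,\eta_2)
 e\big(x(\xi_1+\xi_2)+y(\eta_1+\eta_2)\big)d\xi d\eta,
\]
where, for two subspaces $\Gamma_1,\Gamma_2$ of $\R^2$ and sufficiently many $\alpha,\beta$,
\begin{equation}\label{symbol}
 |\partial_\xi^\alpha\partial_\eta^\beta m(\xi,\eta)|\lesssim d_1^{-|\alpha|}d_2^{-|\beta|},
 \qquad d_1:=\dist(\xi,\Gamma_1),\quad d_2:=\dist(\eta,\Gamma_2).
\end{equation}
C. Muscalu, J. Pipher, T. Tao and C. Thiele \cite{MPTT} bounded $T_m$ when both subspaces are points. The case of a point and a line was treated by P. Silva \cite{Si}, and C. Benea and C. Muscalu \cite{BM} reached the range of Theorem \ref{LT} for tensor products of that type.

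This paper concerns the case of two lines, in which both parameters are modulation invariant. The main example is
\begin{equation}\label{double}
 BHT_a\otimes BHT_b(f_1,f_2)(x,y):=p.v.\int_{\R^2}f_1(x-s,y-t)f_2(x+as,y+bt)\frac{ds}{s}\frac{dt}{t}.
\end{equation}
For $a=b=1$ it was shown in \cite{MPTT} to satisfy no H\"older estimate. The counterexample uses the chirps $f_j(x,y)=e(\lambda_jxy)$ of C. Fefferman \cite{F}, for which
\begin{multline}\label{chirp}
 f_1(x-s,y-t)f_2(x+as,y+bt)\\
 =(f_1f_2)(x,y)\,e\big((b\lambda_2-\lambda_1)xt+(a\lambda_2-\lambda_1)ys+(\lambda_1+ab\lambda_2)st\big).
\end{multline}
If $a=b$ and $\lambda_1=a\lambda_2\neq0$, only the term in $st$ survives, and the integral over $1/R<|s|,|t|<R$ has size $\log R$.

W. Dai and G. Lu \cite{DL} asked whether the estimates must fail whenever both singular sets are lines, and what decay of the symbol would restore them. For the diagonal lines they obtained the whole range of Theorem \ref{LT}, provided that the right side of \eqref{symbol} is multiplied by $(1+|\log d_1|)^{-1-\varepsilon}$. This factor allows the scales of the first parameter to be summed absolutely. Without it, their method gives the bound $O(\log R)$ for the truncation above. To our knowledge no better bound was known for any pair of lines.

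Formula \eqref{chirp} suggests that more is true. The terms in $xt$ and $ys$ can be removed together only when $a=b$, and even then a chirp detects only the scales on which $|st|$ has one fixed size.

\begin{qu}\label{question}
Are chirps the only obstruction to bounds for $T_m$ when $\Gamma_1$ and $\Gamma_2$ are lines? In particular, what happens when the two lines are different?
\end{qu}

We answer this question up to a power of the logarithm of the number of scales. Fix non-degenerate lines $\Gamma_1,\Gamma_2$ and exponents in the local $L^2$ range
\begin{equation}\label{range}
 2<p_1,p_2,p_3<\infty,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1,\qquad p:=p_3'.
\end{equation}
Constants implied by $\lesssim$ may depend on the lines and the exponents. A \emph{piece of scale} $(k,l)\in\Z^2$ is a function $m_{k,l}$ that is supported where $\frac12\le2^kd_1\le2$ and $\frac12\le2^ld_2\le2$, and that satisfies $|\partial_\xi^\alpha\partial_\eta^\beta m_{k,l}|\le2^{k|\alpha|+l|\beta|}$ up to a sufficiently large fixed order. In \eqref{double} it corresponds to $|s|\simeq2^k$ and $|t|\simeq2^l$.

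For a bounded sequence $c=(c_{k,l})$, let $\mathbf C(c)$ be the supremum of the norms of
\[
 T_m:L^{p_1}(\R^2)\times L^{p_2}(\R^2)\to L^p(\R^2),\qquad m=\sum_{k,l}c_{k,l}m_{k,l},
\]
over all choices of the pieces. Every symbol satisfying \eqref{symbol} has this form. Put
\[
 \|c\|_\Gamma:=
 \begin{cases}
  \displaystyle\sup_{k,l}|c_{k,l}|&\text{if }\Gamma_1\ne\Gamma_2,\\[2mm]
  \displaystyle\sup_{n\in\Z}\sum_{k+l=n}|c_{k,l}|&\text{if }\Gamma_1=\Gamma_2.
 \end{cases}
\]

\begin{thm}\label{main1}
There is an absolute constant $C_0$ such that, if $N\geq2$ and $c$ has at most $N$ non-zero entries, then
\begin{equation}\label{finite}
 \|c\|_\Gamma\lesssim\mathbf C(c)\lesssim(\log N)^{C_0}\|c\|_\Gamma .
\end{equation}
For an arbitrary bounded sequence $c$,
\begin{equation}\label{infinite}
 \|c\|_\Gamma\lesssim\mathbf C(c)\lesssim\Big\|\big(c_{k,l}\log^{C_0+1}(2+|k|+|l|)\big)_{k,l}\Big\|_\Gamma .
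\end{equation}
\end{thm}

For equal lines, for example, the scales $(k,-k)$ with $1\le k\le N$ produce growth of order $N$, while the scales $(k,-2k)$ produce at most a power of $\log N$. For different lines no set of scales produces power growth. We record the consequences separately.

\begin{thm}\label{main2}
Assume \eqref{range}.
\begin{enumerate}
\item[(i)] Let $a,b\in\R\setminus\{0,-1\}$ and $a\ne b$. The truncation of \eqref{double} to $r_1<|s|<R_1$, $r_2<|t|<R_2$ maps $L^{p_1}\times L^{p_2}$ into $L^p$ with norm
\[
 \lesssim\Big(\log\log\frac{100R_1R_2}{r_1r_2}\Big)^{C_0}.
\]
\item[(ii)] If $\Gamma_1\ne\Gamma_2$, then for all pieces $m_{k,l}$ and all $q>1$,
\[
 \Big(\sum_{k,l\in\Z}\Big|\int T_{m_{k,l}}(f_1,f_2)f_3\Big|^q\Big)^{1/q}\lesssim_q\prod_{j=1}^3\|f_j\|_{p_j}.
\]
\item[(iii)] If $\Gamma_1\ne\Gamma_2$ and \eqref{symbol} holds with the additional factor
\[
 \big(\log(2+|\log d_1|+|\log d_2|)\big)^{-C_0-1}
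\]
on the right, then $T_m$ maps $L^{p_1}\times L^{p_2}$ boundedly into $L^p$.
\end{enumerate}
\end{thm}

All three statements fail for equal lines, by \eqref{chirp} and the lower bound in Theorem \ref{main1}. Statement (ii) then fails for every finite $q$.

\begin{rem}
We do not prove that the untruncated operator \eqref{double} is bounded when $a\neq b$. This would follow from (ii) with $q=1$, which we leave open. We also do not go beyond \eqref{range}. Thus our results do not contain the theorem of \cite{DL} quoted above, which covers more exponents and needs no decay in $d_2$.
\end{rem}

The usual proof of Theorem \ref{LT} sorts wave packets into trees and counts the trees by a Bessel inequality. With two parameters there is no such inequality, since a chirp looks like a plane wave on every rectangle of a certain area, whatever its shape. We describe this failure of orthogonality instead. On each horizontal line we reduce to functions with few frequencies, and we regard the pairs (frequency, height) as a subset of the plane. A subset with few additive quadruples contributes very little. The rest is covered by generalized progressions. At all but a few scales, the part of a progression that matters splits into thin neighbourhoods of straight lines $\xi=\xi_0+\sigma y$, which we call tubes. A tube of slope $\sigma$ behaves like the chirp $e(\sigma xy)$: its horizontal frequency moves with $y$, and its vertical frequency moves with $x$, at the same rate $\sigma$. Tubes of two different inputs can interact on a large set only if the ratio of their slopes is the one prescribed by $\Gamma_1$ and also the one prescribed by $\Gamma_2$. For different lines both slopes must then be negligible.

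Several ingredients are borrowed. The study of additive quadruples in the graph of a frequency function comes from W. T. Gowers \cite{G}, and we rely on the bounds of T. Sanders \cite{Sa}. Additive combinatorics was applied to truncated multilinear singular integrals by T. Tao \cite{T}. We use the Rademacher--Menshov argument as in the multi-frequency lemma of J. Bourgain \cite{B}. The proof of Lemma \ref{three} combines the tree estimate of \cite{LT1} with the halving argument of M. Christ and A. Kiselev \cite{CK}. The discretization follows \cite{MTT,DL}, and Section 2.2 is a John--Nirenberg iteration over open sets in the spirit of \cite{CF}.

In Section 2 we reduce the upper bound in \eqref{finite} to a weak type estimate for model sums. Section 3 contains the one-dimensional tools and the decomposition into tubes. Theorems \ref{main1} and \ref{main2} are proved in Sections 4 and 5.

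\section{Reduction to a weak type estimate for model sums}

We write $X\lessapprox Y$ for $X\lesssim(\log N)^CY$ with $C$ absolute. Points of the plane are $z=(x,y)$. The symbol $\E$ denotes an average, and $*_x$, $*_y$ denote convolution in one variable. Put $\langle x\rangle:=(1+|x|^2)^{1/2}$ and $w_k(x):=2^{-k}\langle2^{-k}x\rangle^{-2}$. If $|\phi(x)|\le\langle x\rangle^{-2}$ and the points of $\Theta\subset\R$ are at mutual distance $\gtrsim2^{-k}$, then
\begin{equation}\label{bessel}
 \sum_{\theta\in\Theta}\Big|\int F(x')2^{-k}\phi(2^{-k}(x-x'))e(-\theta x')dx'\Big|^2\lesssim|F|^2*w_k(x).
\end{equation}
This is Bessel's inequality for separated frequencies, applied on each interval of length $2^k$. The same holds in two variables with the weight $w_{k,l}:=w_k\otimes w_l$.

\subsection{Discretization}
Write $\Gamma_1=\R(\gamma_1,\gamma_2)$ and $\Gamma_2=\R(\delta_1,\delta_2)$, and put $\gamma_3:=-\gamma_1-\gamma_2$, $\delta_3:=-\delta_1-\delta_2$. These six numbers are non-zero, and
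\begin{equation}\label{det}
 \gamma_i\delta_j-\gamma_j\delta_i=\pm(\gamma_1\delta_2-\gamma_2\delta_1)\ne0
 \qquad\text{if }i\ne j\text{ and }\Gamma_1\ne\Gamma_2 .
\end{equation}
Let $\rho\ge2$ be the larger of $2(|\gamma_1|+|\gamma_2|)/|\gamma_3|$ and $2(|\delta_1|+|\delta_2|)/|\delta_3|$. It does not depend on the lengths of the spanning vectors, which we take very small. Given real numbers $\tau_j,\tau'_j$ with
\begin{equation}\label{sep}
 |\tau_i-\tau_j|\ge3\rho,\qquad|\tau_i'-\tau_j'|\ge3\rho\qquad(i\ne j),
\end{equation}
we define, for integers $k,u,l,v$, the frequency intervals
\[
 \omega^j_{k,u}:=2^{-k}\gamma_j\big(u+\tau_j+[-\rho,\rho]\big),\qquad
 \varpi^j_{l,v}:=2^{-l}\delta_j\big(v+\tau'_j+[-\rho,\rho]\big).
\]
Their lengths are at most $2^{-k-1}$ and $2^{-l-1}$.

\begin{defn}
\emph{Windows} are functions $\varphi^j,\psi^j$ with Fourier supports in $\omega^j_{0,0}$ and $\varpi^j_{0,0}$ respectively. They are \emph{normalized} if they and their first derivatives are bounded by $\langle x\rangle^{-10}$. For $P=(k,u,l,v)$ put $\Phi^j_P:=\varphi^j_{k,u}\otimes\psi^j_{l,v}$, where
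\[
 \varphi^j_{k,u}(x):=2^{-k}\varphi^j(2^{-k}x)e(2^{-k}\gamma_jux),\qquad
 \psi^j_{l,v}(y):=2^{-l}\psi^j(2^{-l}y)e(2^{-l}\delta_jvy).
\]
The associated \emph{model sum} is
\[
 \cS:=\sum_{k,l}|c_{k,l}|\,\cS_{k,l},\qquad \cS_{k,l}(z):=\sum_{u,v}\prod_{j=1}^3|f_j*\Phi^j_P(z)|.
\]
\end{defn}

\begin{prop}\label{weak}
If the windows are normalized and $c$ has at most $N$ non-zero entries, then
$\|\cS\|_{L^{2/3,\infty}}\lessapprox\|c\|_\Gamma\prod_j\|f_j\|_2$.
\end{prop}

We first show that this implies the upper bound in \eqref{finite}. Let $\chi$ be smooth and supported in $[-1,1]$, with $\sum_u\chi(t-u)=1$. Let $\vartheta$ be a Gevrey function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, with $|\check\vartheta(x)|\lesssim\exp(-|x|^{1/2})$. Given integers $u,\tau_2$, put $\tau_1:=0$, $\tau_3:=-\gamma_2\tau_2/\gamma_3$, $\xi_3:=-\xi_1-\xi_2$ and
\[
 t_j:=2^k\xi_j/\gamma_j-u-\tau_j,\qquad\text{so that }\sum_j\gamma_jt_j=0 .
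\]
Define $t_j'$ in the same way from $l,\eta,\delta,v,\tau_2'$. Split $m_{k,l}$ by the partition of unity $\chi(t_1)\chi(t_2)\chi(t_1')\chi(t_2')$. Since
\[
 d_1=|\gamma_1\gamma_2|(\gamma_1^2+\gamma_2^2)^{-1/2}\,|\xi_1/\gamma_1-\xi_2/\gamma_2|,
\]
only boundedly many $\tau_2$ occur, and all are large because $(\gamma_1,\gamma_2)$ is short. The same is true of $\tau_2'$, so \eqref{sep} holds.

Expand each term in a Fourier series in $(t_1,t_2,t_1',t_2')\in[-2,2]^4$. Multiply the series by $\vartheta(t_1)\vartheta(t_2)\vartheta(2t_3/\rho)$ and by the same expression in the $t'_j$, which recovers the term. This bounds $|\int T_m(f_1,f_2)f_3|$ by boundedly many sums $\sum_{n\in\Z^4}\langle n\rangle^{-C}\|\cS^{(n)}\|_1$, with $C$ as large as we wish. The windows of $\cS^{(n)}$ are translates by $O(|n|)$ of fixed modulated dilates of $\check\vartheta$. It therefore suffices to prove, for translates by at most $D\geq1$, that
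\begin{equation}\label{strong}
 \|\cS\|_1\lessapprox D^{O(1)}\|c\|_\Gamma\prod_j\|f_j\|_{p_j}.
\end{equation}

\subsection{From the weak type estimate to $L^p$ estimates}
For a dyadic rectangle $R$ of dimensions $2^k\times2^l$, put $s_R:=|c_{k,l}|\sup_R\cS_{k,l}$. The spectrum of $f_j*\Phi^j_P$ lies in a rectangle of dimensions $2^{-k-1}\times2^{-l-1}$, so the sampling formula gives
\[
 \sup_R|f_j*\Phi_P^j|\lesssim\sum_{n\in\Z^2}\langle n\rangle^{-100}\,|f_j*\Phi^j_P(z+(2^kn_1,2^ln_2))|\qquad(z\in R).
\]
The terms on the right come from translated windows. Proposition \ref{weak} thus yields
\begin{equation}\label{weakR}
 \Big\|\sum_Rs_R1_R\Big\|_{L^{2/3,\infty}}\le B\prod_j\|f_j\|_2,\qquad B\lessapprox D^{O(1)}\|c\|_\Gamma .
\end{equation}

Let $\lambda:=CD\log^3N$ with $C$ large, and let $s^0_R$ be the number $s_R$ computed for the functions $f_j1_{\lambda R}$. By the decay of $\check\vartheta$ and \eqref{bessel},
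\[
 |s_R-s_R^0|\lesssim D^{O(1)}N^{-2}|c_{k,l}|\prod_j(|f_j|^2*w_{k,l})^{1/2}\qquad\text{on }R.
\]
There are at most $N$ pairs $(k,l)$, so by H\"older's inequality this error is acceptable both in \eqref{strong} and in \eqref{weakR}. Hence \eqref{weakR} holds for $s^0_R$, and we must bound $\sum_Rs_R^0|R|$.

Let $f_j^*$ be the decreasing rearrangement of $f_j$, and put
\[
 \Psi(t):=\prod_j\Big(\frac1t\int_0^t(f_j^*)^2\Big)^{1/2}.
\]
Let $\mathcal R$ be a finite family of dyadic rectangles whose union has measure at most $t$. By the strong maximal theorem, the union of the $\lambda R$ has measure $O(\lambda^4t)$. Apply \eqref{weakR} to the restrictions of the $f_j$ to this union. The set
\[
 E:=\Big\{\sum_{R\in\mathcal R}s^0_R1_R>C'B\lambda^6\Psi(t)\Big\}
\]
then has measure $O(t/C'^{2/3})$. Let $\mathcal R'$ consist of those $R\in\mathcal R$ with $|R\cap E|>|R|/2$. If $C'$ is large, their union has measure at most $t/2$. The remaining rectangles satisfy
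\[
 \sum_{R\in\mathcal R\setminus\mathcal R'}s_R^0|R|\le2\int_{E^c}\sum_{R\in\mathcal R}s^0_R1_R\lesssim B\lambda^6t\Psi(t).
\]
Repeat with $\mathcal R'$ and $t/2$ until no rectangle is left. Since $\Psi$ is non-increasing, the total is $\lesssim B\lambda^6\int_0^\infty\Psi$. H\"older's inequality and Hardy's inequality in $L^{p_j/2}$ now give \eqref{strong}.

\subsection{Normalizations}
We may assume that $N$ is a large power of two. Put
\begin{equation}\label{param}
 M:=N^{100},\qquad K:=2^{\lceil\log^8N\rceil},\qquad W:=K^3,\qquad 2^L:=W^{100}.
\end{equation}
Then $L$ is an even integer, $L\lessapprox1$, and $K$ exceeds each quantity of size $\exp(O(\log^7N))$ that we shall meet. Splitting $k$ and $l$ into residue classes modulo $L$, we may assume that $c$ is supported in $\cK\times\cL$, where $\cK$ and $\cL$ are $L$-separated sets of exactly $N$ integers. From now on $k\in\cK$ and $l\in\cL$. We say that a property holds \emph{typically} if it holds for all $z$ outside a set of measure $\lessapprox1$.

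\begin{prop}\label{core}
Suppose that the windows are normalized and $\min\cL\ge L$. Suppose that each $f_j$ is compactly supported, is constant in $y$ on each interval $[n,n+1)$, $n\in\Z$, and has $\|f_j\|_2\le1$. Then typically $\cS(z)\lesssim\|c\|_\Gamma$.
\end{prop}

This implies Proposition \ref{weak}. By Fatou's lemma it is enough to consider dyadic step functions with $\|f_j\|_2=1$. Dilating $x$ and $y$ by powers of two translates $c$ and preserves $\|c\|_\Gamma$. An area-preserving dilation therefore removes the conditions on $\min\cL$ and on the unit intervals. Applying the result to $2^{-n/2}f_j(2^{-n}x,y)$, we obtain $|\{\cS>C2^{3n/2}\|c\|_\Gamma\}|\lessapprox2^{-n}$ for every $n\in\Z$, as required.

\section{Majorizing measures, sparse spectra and tubes}

\subsection{Majorizing measures}
Measures are finite and positive, and $\|\mu\|$ denotes the total mass.

\begin{lem}\label{three}
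For measures $\mu_1,\mu_2,\mu_3$ on $\R^2$,
\[
 \sum_P\prod_j\mu_j(\omega^j_{k,u}\times\varpi^j_{l,v})^{1/2}\lesssim\prod_j\|\mu_j\|^{1/2}.
\]
\end{lem}
\begin{proof}
It suffices to prove the one-dimensional inequality and to apply it in each variable. Dilating each measure separately, we may take $\gamma_j=1$ in the definition of $\omega^j_{k,u}$. We also take $\|\mu_j\|=1$. Let $\mu:=\sum_j\mu_j$, and let $\Omega_{k,u}$ be the convex hull of the three intervals $\omega^j_{k,u}$.

Fix a dyadic number $t<3$, and consider the pairs $(k,u)$ with $t<\mu(\Omega_{k,u})\le2t$. Each such hull contains one of the points $\theta=\inf\{x:\mu((-\infty,x])\ge nt\}$, $1\le n\le3/t$. Fix $\theta$. There are $O(1)$ hulls containing it for each $k$, and the union of all those under consideration has $\mu$-measure at most $4t$. By \eqref{sep}, at least two of the three intervals in each hull lie at distance $\simeq2^{-k}$ from $\theta$, and such intervals have bounded overlap. We apply Cauchy--Schwarz to these two factors and bound the third by $(2t)^{1/2}$. Thus $\theta$ contributes $O(t^{3/2})$, and the whole sum is $\lesssim\sum_tt^{1/2}\lesssim1$.
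\end{proof}

In the next three lemmas we omit the index $j$. They also hold with $\psi,\varpi,\cL$ in place of $\varphi,\omega,\cK$.

\begin{lem}\label{RM}
Let $X$ be a set of at most $K$ elements with three total orders. There is a family of non-empty subsets $\nu\subset X$, called nodes, such that each element lies in $\lessapprox1$ nodes and the following holds. Choose an element $i(\nu)$ of each node. Let $\xi_i\in\R$ be non-decreasing in the first order, let $X'$ be an intersection of intervals in the other two orders, and let $h_i\in\mathbb C$. Then
\begin{equation}\label{RMeq}
 \Big|\sum_{i\in X'}\widehat{\varphi_{k,u}}(\xi_i)h_i\Big|^2
 \lessapprox\sum_{\nu:\ \xi_{i(\nu)}\in\omega_{k,u}}\Big|\sum_{i\in\nu}h_i\Big|^2 .
\end{equation}
\end{lem}
\begin{proof}
Number the elements in each order. Take as nodes the non-empty intersections of three dyadic intervals, one for each order. Each element lies in $O(\log^3K)$ nodes, and each intersection of three intervals is a disjoint union of $O(\log^3K)$ nodes. The function $\widehat{\varphi_{k,u}}$ has variation $O(1)$, so it is a superposition, of total mass $O(1)$, of indicators of subintervals of $\omega_{k,u}$. Now apply Cauchy--Schwarz.
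\end{proof}

\subsection{Sparse spectra}
Bisect the ordered set $\cK$ repeatedly into a lower and an upper half. The $2N-1$ sets obtained, including $\cK$, are its \emph{blocks}. For a block $\fb$, let $\mathcal I_\fb$ be the family of dyadic intervals of length $2^{\max\fb+L/2}$. A function $G\in L^2(\R)$ is \emph{$\fb$-sparse} if on each $I\in\mathcal I_\fb$ its Fourier series $\sum_{\xi\in|I|^{-1}\Z}g_I(\xi)e(\xi x)$ has at most $M$ non-zero terms. We then write
\[
 G\circledast\varphi_{k,u}(x):=\sum_\xi g_I(\xi)\widehat{\varphi_{k,u}}(\xi)e(\xi x)\qquad(x\in I).
\]

\begin{lem}\label{sparse}
\emph{(a)} If $G$ is $\fb$-sparse and $k\in\fb$, then
\[
 \big\|\sup_u|G*\varphi_{k,u}-G\circledast\varphi_{k,u}|\big\|_2\lesssim M^{-1}\|G\|_2 .
\]
\emph{(b)} For $F\in L^2(\R)$ there are functions $F_k,E_k$ and $\fb$-sparse functions $G_\fb$ such that $F=F_k+\sum_{\fb\ni k}G_\fb+E_k$ for every $k\in\cK$, and
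\[
 \sum_k\|F_k\|_2^2+\sum_\fb\|G_\fb\|_2^2\lessapprox\|F\|_2^2,\qquad
 \big\|\sup_u|E_k*\varphi_{k,u}|\big\|_2\lessapprox M^{-1/4}\|F\|_2 .
\]
\end{lem}
\begin{proof}
(a) Let $h_I^2:=\E_I|G|^2$, so that $|G|\le M^{1/2}h_I$ on $I$. For $x\in I$, the quantity $G\circledast\varphi_{k,u}(x)$ is the convolution of $\varphi_{k,u}$ with the periodic extension of $G|_I$. The difference is therefore an integral over the complement of $I$, and it is
\[
 \lesssim M^{1/2}\langle2^{-k}\dist(x,\partial I)\rangle^{-1}\sum_{n\in\Z}\langle n\rangle^{-2}h_{I+n|I|}.
\]
This function has $L^2$ norm $O(M^{1/2}2^{-L/4}\|G\|_2)$.

(b) We attach a function to each block, starting from $H_\cK:=F$. Suppose that a block with lower half $\fb$ and upper half $\fb'$ carries the function $H$. Define $G_\fb$ by keeping the $M$ largest Fourier coefficients of $H$ on each $I\in\mathcal I_\fb$, and put
\[
 H_{\fb'}:=G_\fb,\qquad H_\fb:=H-G_\fb .
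\]
For blocks that are not lower halves put $G_\fb:=0$, and let $F_k:=H_{\{k\}}$. Each splitting is orthogonal, so the squared norms in each generation add up to $\|F\|_2^2$. This gives the first estimate.

Following the blocks that contain $k$ gives the stated identity. The term $E_k$ is the sum of the functions $H_\fb$ over the steps at which $k\in\fb'$. Consider such a step, and let $h$ equal $h_I:=(\E_I|H|^2)^{1/2}$ on each $I\in\mathcal I_\fb$. The Fourier coefficients of $H_\fb$ on $I$ are at most $M^{-1/2}h_I$, so their $\ell^4$ norm is at most $M^{-1/4}h_I$. Those of any exponential $e(\theta x)$ have $\ell^{4/3}$ norm $O(1)$. Hence $|\E_IH_\fb e(-\theta x)|\lesssim M^{-1/4}h_I$ for all real $\theta$. Since $|I|\le2^{k-L/2}$, freezing the window on each $I$ gives
\[
 \sup_u|H_\fb*\varphi_{k,u}|\lesssim(M^{-1/4}+2^{-L/2})\,h*w_k .
\]
Finally, $\|h\|_2\le\|F\|_2$ and there are at most $\log_2N$ steps.
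\end{proof}

\begin{lem}\label{major}
For $F\in L^2(\R)$ there are measures $\mu_x$ on $\R$ and a function $\mathcal E$ such that
\[
 |F*\varphi_{k,u}(x)|\le\mu_x(\omega_{k,u})^{1/2}+\mathcal E(x)\qquad(k\in\cK,\ u\in\Z),
\]
with $\int\|\mu_x\|dx\lessapprox\|F\|_2^2$ and $\|\mathcal E\|_2\lesssim N^{-20}\|F\|_2$.
\end{lem}
\begin{proof}
By Lemma \ref{sparse}, $F*\varphi_{k,u}$ equals $F_k*\varphi_{k,u}+\sum_{\fb\ni k}G_\fb\circledast\varphi_{k,u}$ up to an acceptable error. For every $k,u$, place the mass $|F_k*\varphi_{k,u}(x)|^2$ at the centre of $\omega_{k,u}$. For every $\fb$, apply Lemma \ref{RM} to the frequencies of $G_\fb$ on the interval $I\in\mathcal I_\fb$ containing $x$, with their natural order. Place the mass $|\sum_{\xi\in\nu}g_I(\xi)e(\xi x)|^2$ at the chosen point of each node $\nu$. Let $\mu_x$ be the sum of all these masses times a suitable power of $\log N$. The pointwise bound follows from \eqref{RMeq}, and the integral bound from \eqref{bessel} and Parseval's identity.
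\end{proof}

\subsection{Tubes}
An \emph{additive quadruple} in a set is a solution of $a_1+a_2=a_3+a_4$ in that set. We use the following facts about finite non-empty subsets of a torsion-free abelian group, with $D\ge2$. For the first three see \cite[Chapters 2 and 6]{TV}. The last is \cite[Theorem 1.1]{Sa}.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) If $U$ has at least $|U|^3/D$ additive quadruples, then some $A\subset U$ has $|A|\ge D^{-O(1)}|U|$ and $|A+A|\le D^{O(1)}|A|$.
\item (Pl\"unnecke--Ruzsa) If $|A+A|\le D|A|$, then $|mA-nA|\le D^{m+n}|A|$.
\item (Ruzsa) $A$ is covered by at most $|A+B|/|B|$ translates of $B-B$.
\item (Sanders) If $|A+A|\le D|A|$, then $2A-2A$ contains a generalized arithmetic progression of dimension $O(\log^62D)$ and size at least $\exp(-O(\log^72D))|A|$.
\end{itemize}

We work in the group $\R\times\Z$. Its points are written $(\xi,n)$, and its \emph{rows} are the sets $\R\times\{n\}$. A dyadic interval $J$ with $|J|\geq1$ contains $|J|$ rows. The next lemma says that a set with many additive quadruples has a large subset whose parts are close to lines, and that the subset is spread out at all resolutions well below the error of this approximation.

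\begin{lem}\label{piece}
There is an absolute constant $C_1$ with the following property. Let $J$ be a dyadic interval with $|J|\ge1$. Let $U\subset\R\times(J\cap\Z)$ have at most $M$ points in each row and more than $M^{-10}|J|^3$ additive quadruples. Then there are a set $A\subset U$ with $|A|\ge M^{-C_1}|J|$, a partition of $A$ into $\exp(O(\log^7N))$ parts, and a partition of $[1,\infty)$ into $O(\log^6N)$ intervals, called regimes. Each regime carries numbers $\sigma\in\R$ and $r\ge0$ such that, for every $h$ in the regime:
\begin{enumerate}
\item[(a)] if $(\xi,n)$ and $(\xi',n')$ lie in the same part and $|n-n'|\le h$, then $|\xi-\xi'-\sigma(n-n')|\le r$;
\item[(b)] if $\omega$ is an interval with $|\omega|<r/M$ and $J'$ is a dyadic interval with $|J'|\ge2^Lh$, then $|A\cap(\omega\times J')|\le M^{-C_1-3}|J'|$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $M^{-10/3}|J|\le|U|\le M|J|$. The Balog--Szemer\'edi--Gowers theorem gives $A\subset U$ with $|A|\ge M^{-C_1}|J|$ and $|A+A|\le M^{C_1}|A|$, where $C_1$ is an integer. Take the difference set of the progression given by Sanders' theorem. We obtain a box $Q=\prod_{i=1}^d[-q_i,q_i]$ with $q_i\ge1$ and $d\lesssim\log^6N$, and a linear map $\pi=(\pi_1,\pi_2):\R^d\to\R^2$, such that
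\[
 B:=\pi(Q\cap\Z^d)\subset4A-4A,\qquad|B|\ge\exp(-O(\log^7N))|A|.
\]

Each row of $A+B$ has at most $M^{C_2}$ points, for an absolute integer $C_2$. Indeed, $A$ meets at least $|A|/M$ rows. Choose one point of $A$ in each of them and add these points to a fixed row of $A+B$. The resulting sets are disjoint and lie in $6A-4A$, which has at most $M^{10C_1}|A|$ elements. Put
\[
 H:=M^{C_1+C_2+4},\qquad\varepsilon:=\frac1{(d+1)H}.
\]
By the Pl\"unnecke--Ruzsa inequality and the covering lemma, $A$ is covered by $\exp(O(\log^7N))$ translates of $\pi(2Q\cap\Z^d)$. Cut $2Q$ into $(4/\varepsilon)^d$ translates of $\frac\varepsilon2Q$. This yields a partition of $A$ into $\exp(O(\log^7N))$ parts, in each of which all differences lie in $\pi(\varepsilon Q\cap\Z^d)$.

For $h\ge1$, let $V(h)$ be the real span of
\[
 \Lambda(h):=\{a\in\varepsilon Q\cap\Z^d:|\pi_2a|\le h\}.
\]
These spaces increase with $h$. The regimes are the at most $d+1$ intervals on which $V(h)$ is constant. For a regime with space $V$, put
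\[
 r:=\max\{|\pi_1w|:w\in V\cap\varepsilon Q,\ \pi_2w=0\}.
\]
Equip $V$ with the norm whose unit ball is $V\cap\varepsilon Q$. By the Hahn--Banach theorem, the restriction of $\pi_1$ to $V\cap\ker\pi_2$ has an extension to $V$ of norm $r$. Every extension has the form $\pi_1-\sigma\pi_2$. This defines $\sigma$ and proves (a).

For (b), let $w$ attain the maximum, and let $a_1,\dots,a_{d'}\in\Lambda(h)$ be a basis of $V$. Write $w=a_0+\sum_{i\geq1}t_ia_i$ with $a_0\in\Z^d$ and $|t_i|\le1$. Then $a_0\in(d+1)\varepsilon Q$, $|\pi_2a_0|\le dh$ and $r\le\sum_{i\geq0}|\pi_1a_i|$. So one of these lattice points, say $a$, satisfies
\[
 Ha\in Q,\qquad|\pi_2a|\le dh,\qquad|\pi_1a|\ge\frac r{d+1}>|\omega|.
\]
The translates of $A\cap(\omega\times J')$ by $i\pi a$, $1\le i\le H$, are disjoint subsets of $A+B$. They occupy at most $3|J'|$ rows, because $Hdh\le2^Lh\le|J'|$. Hence $H|A\cap(\omega\times J')|\le3M^{C_2}|J'|$.
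\end{proof}

\begin{defn}
A finite set $Z\subset\R\times\Z$ is \emph{uniform at scale $l$} if $Z\cap(\R\times J)$ has at most $M^{-10}|J|^3$ additive quadruples for each dyadic $J$ of length $2^l$. It is \emph{diffuse at scale $(k,l)$} if $|Z\cap(\omega\times J)|\le|J|/M$ for each such $J$ and each interval $\omega$ with $|\omega|\le2^{-k}$. A \emph{tube} is a non-empty finite set $T\subset\R\times\Z$, together with an affine function $\xi_T$ of slope $\sigma_T$ and a width $r_T\geq0$, such that $|\xi-\xi_T(n)|\le r_T$ for all $(\xi,n)\in T$.
\end{defn}

For a block $\fc$ of $\cL$, let $\mathcal J_\fc$ be the family of dyadic intervals of length $2^{\max\fc+L}$.

\begin{prop}\label{tubes}
Let $Z\subset\R\times\Z$ be finite, with at most $M$ points in each row, and let $\min\cL\geq L$. There are subsets $U_l,Y_l$ $(l\in\cL)$ and $Z_\fc$ $(\fc$ a block of $\cL)$ with the following properties.
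\begin{enumerate}
\item[(i)] For each $l$, the set $Z$ is the disjoint union of $U_l$, $Y_l$ and the $Z_\fc$ with $\fc\ni l$. Each point lies in $\lessapprox1$ of all the sets $Y_l$ and $Z_\fc$.
\item[(ii)] $U_l$ is uniform at scale $l$.
\item[(iii)] For each $J\in\mathcal J_\fc$, the set $Z_\fc\cap(\R\times J)$ is partitioned into at most $K$ tubes. The intervals $J\in\mathcal J_\fc$ for which this set is non-empty have total length at most $K|Z|$.
\item[(iv)] For $l\in\fc$ and every $k$, the union of the tubes of $Z_\fc$ with $r_T>M2^{-k}$ is diffuse at scale $(k,l)$.
\end{enumerate}
\end{prop}
\begin{proof}
Go through $\cL$ in decreasing order. At stage $l$, as long as the remaining set is not uniform at scale $l$, choose an offending interval $J_A$ of length $2^l$ and remove the set $A$ given by Lemma \ref{piece}. Let $U_l$ be what remains after stage $l$. Then (ii) holds. At most $M^{C_1+1}$ removed sets share one interval $J_A$. Thus the intervals $J_A$ have overlap at most $M^{C_1+2}$, and $\sum_A|J_A|\le M^{C_1}|Z|$.

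Call $A$ \emph{stable at $l$} if it was removed at a stage larger than $l$, and $2^{l-L}$ and $2^{l+L}$ lie in the same regime of $A$. Let $Y_l$ be the union of the sets that were removed at stages $\ge l$ and are not stable at $l$. Since $\cL$ is $L$-separated, each $A$ occurs in $O(\log^6N)$ of the $Y_l$. The stable values of $l$ belonging to one regime are consecutive in $\cL$. Split them into $O(\log N)$ blocks, and say that $A$ \emph{uses} these blocks. Let $Z_\fc$ be the union of the sets that use $\fc$. This gives (i).

If $A$ uses $\fc$, then $J_A$ is a union of intervals $J\in\mathcal J_\fc$. The tubes are the non-empty intersections of the parts of $A$ with the sets $\R\times J$, with the slope and width of the regime in question. They are tubes by Lemma \ref{piece}(a) with $h=|J|$, and (iii) follows from the bounds on the $J_A$. For (iv), apply Lemma \ref{piece}(b) with $h=2^{l-L}$. Then sum over the at most $M^{C_1+2}$ sets $A$ that use $\fc$ and meet a given dyadic interval of length $2^l$.
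\end{proof}

\section{Proof of Theorem \ref{main1}}

We prove Proposition \ref{core}. In Sections 4.1--4.3 we treat one function $f=f_j$ and omit the index $j$.

\subsection{Classes of arrays}
An \emph{array} is a function $X(z,P)$, where $P=(k,u,l,v)$. It is \emph{negligible} if typically $\sup_P|X(z,P)|\lesssim N^{-10}$. By Chebyshev's inequality this holds whenever $\|\sup_{u,v}|X|\,\|_2\lessapprox N^{-20}$ for all $k,l$. In the following definition, a negligible array may be added to the right side of each bound for $|X|$.

\begin{defn}
An array $X$ is
\begin{itemize}
\item \emph{majorized} if $|X|\le\mu_z(\omega_{k,u}\times\varpi_{l,v})^{1/2}$ for measures on $\R^2$ that typically satisfy $\|\mu_z\|\lesssim1$;
\item of \emph{type H} if $|X|\le\mu_{z,k,u}(\varpi_{l,v})^{1/2}$ for measures on $\R$ that typically satisfy $\sum_{k,u}\|\mu_{z,k,u}\|\lesssim1$;
\item of \emph{type V} if $|X|\le\mu_{z,l,v}(\omega_{k,u})^{1/2}$ for measures on $\R$ that typically satisfy $\sum_{l,v}\|\mu_{z,l,v}\|\lesssim1$.
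\end{itemize}
\end{defn}

Each class is closed under the addition of two arrays. An array of type H is majorized: place $\mu_{z,k,u}$ on the vertical line through the centre of $\omega_{k,u}$. The same holds for type V. To verify a bound on the total mass, it suffices to show that its integral in $z$ is $\lessapprox1$.

\begin{lem}\label{types}
Let $h_\iota\in L^2(\R^2)$ carry labels $k(\iota)\in\cK$, and let $\sum_\iota\|h_\iota\|_2^2\lessapprox1$. If
\[
 |X(z,P)|^2\lessapprox\sum_{\iota:\ k(\iota)=k}|h_\iota*\Phi_P(z)|^2,
\]
then $X$ is of type H. The same statement with labels in $\cL$ gives type V.
\end{lem}
\begin{proof}
For each $x$, apply Lemma \ref{major} in the variable $y$ to $h_\iota*_x\varphi_{k(\iota),u}$. Add the measures that belong to the same $(k,u)$, and add the squares of all the errors. The required bounds follow from $\sum_u\|h_\iota*_x\varphi_{k,u}\|_2^2\lesssim\|h_\iota\|_2^2$. The second statement is symmetric.
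\end{proof}

\subsection{Decomposition of the coefficients}
Apply Lemma \ref{sparse}(b) on each horizontal line. We obtain compactly supported functions $F_k$ and $G_\fb$ on $\R^2$, constant in $y$ on the intervals $[n,n+1)$. By Lemma \ref{types}, the array $F_k*\Phi_P$ is of type H.

A \emph{strip} is a pair $(\fb,I)$ with $I\in\mathcal I_\fb$; it occupies the set $I\times\R$. On a strip we write $G_\fb(x,y)=\sum_\xi g(\xi,y)e(\xi x)$ and put
\[
 Z:=\{(\xi,n):|g(\xi,n)|>M^{-2}\}.
\]
In integrals, a point $(\xi,n)$ stands for the segment $\{\xi\}\times[n,n+1)$. For $S\subset Z$, $x\in I$ and $k\in\fb$, define
\begin{align*}
 f[S](z)&:=\sum_{\xi:\,(\xi,y)\in S}g(\xi,y)e(\xi x),\\
 X[S](z,P)&:=\int\sum_{\xi:\,(\xi,y')\in S}g(\xi,y')\,\widehat{\varphi_{k,u}}(\xi)e(\xi x)\,\psi_{l,v}(y-y')\,dy'.
\end{align*}
We extend $f[S]$ by zero outside the strip. Disjoint subsets of $Z$ give orthogonal functions. Below, for each $\fb$ we always use the strip that contains $z$. The coefficients outside $Z$ contribute $O(M^{-1})$ for each $\fb$. Hence, by Lemma \ref{sparse},
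\begin{equation}\label{first}
 f*\Phi_P=F_k*\Phi_P+\sum_{\fb\ni k}X[Z]+\text{negligible}.
\end{equation}

We have $\sum_\fb\|G_\fb\|_2^2\lessapprox1$. By the weak type $(1,1)$ of the maximal function in $y$, typically
\begin{equation}\label{good}
 \int\sum_\xi|g(\xi,y')|^2w_l(y-y')dy'\lesssim1
\end{equation}
for all $l$ and all strips containing $z$. For a given strip this is a condition on $y$ alone. When it holds, Cauchy--Schwarz gives, for any function $\lambda\ge0$ on $Z$,
\[
 \int\sum_\xi\lambda|g|\,|\psi_{l,v}(y-y')|dy'
 \lesssim\Big(\int\sum_\xi\lambda(\xi,y')^2\,2^{-l}\langle2^{-l}(y-y')\rangle^{-18}dy'\Big)^{1/2}.
\]
Since rows have at most $M$ points, we obtain three rules, valid under \eqref{good}.
\begin{enumerate}
\item[(R1)] If $S$ is diffuse at scale $(k,l)$, then $X[S]=O(M^{-1/2})$.
\item[(R2)] Any set of heights with $|y-y'|\ge W2^l$ contributes $O(W^{-2})$ to $X[S]$.
\item[(R3)] Changing the factor $\widehat{\varphi_{k,u}}(\xi)e(\xi x)$ by $O(\varepsilon\langle2^{-l}(y-y')\rangle)$ changes $X[S]$ by $O(M^{1/2}\varepsilon)$.
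\end{enumerate}
We now apply Proposition \ref{tubes} to the set $Z$ of each strip and treat the resulting sets in turn.

\smallskip
\emph{The uniform sets.} Fix a strip and a dyadic interval $J$ of length $2^l$. Let $h_J^2:=\E_{y\in J}\sum_\xi|g(\xi,y)|^2$, and consider the $|I|$-periodic function
\[
 q_J(x):=\sup_\eta\Big|\frac1{|J|}\sum_{(\xi,n)\in U_l,\ n\in J}g(\xi,n)e(\xi x-\eta n)\Big|.
\]
We claim that $\E_Iq_J^2\lesssim M^{-2}h_J^2$. The rows with $\sum_\xi|g|^2>M^2h_J^2$ form a proportion at most $M^{-2}$ of $J$. Their contribution is acceptable, by Cauchy--Schwarz in $n$ and Parseval's identity in $x$. Let $\Sigma(x,\eta)$ be the unnormalized sum over the other rows. By uniformity,
\[
 \E_{x\in I}\int_0^1|\Sigma(x,\eta)|^4d\eta\le(Mh_J)^4M^{-10}|J|^3 .
\]
Since $\Sigma^2$ has at most $2|J|$ frequencies in $\eta$, we have $\sup_\eta|\Sigma|^4\le2|J|\int_0^1|\Sigma|^4d\eta$. The claim follows.

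On $J$, the function $y'\mapsto\psi(2^{-l}(y-y'))$ is a superposition of exponentials of total mass $O(\langle2^{-l}\dist(y,J)\rangle^{-10})$, by the bounds on $\psi$ and its derivative. Therefore
\[
 \sup_{u,v}|X[U_l](z,P)|\lesssim\sum_J\langle2^{-l}\dist(y,J)\rangle^{-10}\,q_J*w_k(x).
\]
The norm of the right side in $L^2(I\times\R)$ is $O(M^{-1}\|G_\fb\|_{L^2(I\times\R)})$. Thus the sets $U_l$ contribute a negligible array to \eqref{first}.

\smallskip
\emph{The sets $Y_l$.} Let $h_{\fb,l}$ be the sum of the functions $f[Y_l]$ over the strips of $\fb$. By Proposition \ref{tubes}(i), $\sum_{\fb,l}\|h_{\fb,l}\|_2^2\lessapprox1$. By Lemma \ref{sparse}(a), we may replace $X[Y_l]$ by $h_{\fb,l}*\Phi_P$ with a negligible error. So these sets contribute an array of type V, by Lemma \ref{types}.

\smallskip
\emph{Wide tubes.} Summing over all tubes of all strips, Proposition \ref{tubes}(i) gives
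\begin{equation}\label{energy}
 \sum_T\|f[T]\|_2^2\lessapprox1 .
\end{equation}
At scale $(k,l)$ only the $O(\log^2N)$ pairs of blocks with $k\in\fb$ and $l\in\fc$ occur. The tubes with $r_T>M2^{-k}$ contribute a negligible array, by Proposition \ref{tubes}(iv) and (R1).

A given tube satisfies $2^{-k-L/2}<r_T\le M2^{-k}$ for at most one $k\in\cK$. Let $h_{\fb,\fc,k}$ be the sum of the $f[T]$ over the tubes with this property and with blocks $\fb,\fc$. By \eqref{energy}, Lemma \ref{sparse}(a) and Lemma \ref{types}, these tubes contribute an array of type H.

\smallskip
\emph{Steep tubes.} Put $\kappa_T:=2^{k+l}|\sigma_T|$; this number depends on the scale. Suppose that $r_T\le2^{-k-L/2}$ and $\kappa_T>W$. If $|\omega|\le2^{-k}$, then $T$ meets $\omega\times\Z$ in at most $1+3\cdot2^{-k}/|\sigma_T|\le4\cdot2^l/W$ rows. Since $4KM/W\le1/M$, the union of these tubes of $Z_\fc$ is diffuse at scale $(k,l)$. They contribute a negligible array by (R1).

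\smallskip
\emph{The remaining tubes.} A tube with blocks $\fb,\fc$ is \emph{admissible at $(k,l)$} if
\[
 k\in\fb,\qquad l\in\fc,\qquad r_T\le2^{-k-L/2},\qquad\kappa_T\le W .
\]
It is then \emph{flat} if $\kappa_T\le W^{-1}$, and \emph{critical} otherwise. As $l\ge L$, an admissible tube satisfies, also at non-integer heights,
\begin{equation}\label{thin}
 |\xi-\xi_T(y')|\le r_T+|\sigma_T|\le2^{1-k-L/2}\qquad\text{for }(\xi,y')\in T .
\end{equation}

If $T$ belongs to the strip $(\fb,I)$ and to $J\in\mathcal J_\fc$, its \emph{box} is $B_T:=I\times J$. Boxes with different pairs $(\fb,\fc)$ are regarded as different. The sum of $|I||Z|$ over all strips is at most $M^4\sum_\fb\|G_\fb\|_2^2$. So Proposition \ref{tubes}(iii) gives
\begin{equation}\label{count}
 \sum_T1_{B_T}\le K^2,\qquad\sum_T|B_T|\le K^3 .
\end{equation}

Cut each box horizontally at the heights where two distinct lines $\xi_T$ of that box cross. This produces at most $K^2$ rectangles, which we call \emph{cells}. Discard the points of $I\times\R$ whose height is within $W2^{\max\fc}$ of the top or bottom of one of these cells. Altogether we discard a set of measure $O(K^5W2^{-L})$. At the remaining points, (R2) allows us to ignore the admissible tubes whose boxes do not contain $z$.

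Let $\cT(z,k,l)$ be the set of tubes that are admissible at $(k,l)$ and have $z\in B_T$. We have proved that
\begin{equation}\label{decomp}
 f*\Phi_P(z)=X^H(z,P)+X^V(z,P)+\sum_{T\in\cT(z,k,l)}X[T](z,P),
\end{equation}
where $X^H$ is of type H and $X^V$ is of type V.

\subsection{Estimates for flat tubes}

\begin{lem}\label{flat}
The sum over the flat tubes in \eqref{decomp} is majorized.
\end{lem}
\begin{proof}
Fix a cell $\Omega$. For each tube $T$ of its box put $f_T:=f[T]1_\Omega$. Let $z\in\Omega$ be a point that satisfies \eqref{good} and was not discarded. If $T$ is flat, then \eqref{thin} gives
\[
 |\widehat{\varphi_{k,u}}(\xi)-\widehat{\varphi_{k,u}}(\xi_T(y))|\lesssim W^{-1}\langle2^{-l}(y-y')\rangle\qquad\text{for }(\xi,y')\in T .
\]
Apply (R2) and (R3) to the union of the flat tubes of the box. Their contribution is
\begin{equation}\label{frozen}
 \sum_{T\text{ flat}}\widehat{\varphi_{k,u}}(\xi_T(y))\;f_T*_y\psi_{l,v}(z)+O(M^{1/2}W^{-1}).
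\end{equation}

Order the tubes of the box by $\xi_T(y)$, by $r_T$ and by $|\sigma_T|$. The first order can be chosen independently of $z\in\Omega$, since no two lines cross inside a cell. For $k\in\fb$ and $l\in\fc$, the flat tubes form an intersection of intervals in the other two orders. For the nodes of Lemma \ref{RM}, put $f_\nu:=\sum_{T\in\nu}f_T$ and choose $T(\nu)\in\nu$. The squared modulus of the sum in \eqref{frozen} is then
\[
 \lessapprox\sum_{\nu:\ \xi_{T(\nu)}(y)\in\omega_{k,u}}|f_\nu*_y\psi_{l,v}(z)|^2 .
\]
By orthogonality and \eqref{energy}, the sum of $\|f_\nu\|_2^2$ over all nodes of all cells is $\lessapprox1$.

Apply Lemma \ref{major} to $f_\nu$ in the variable $y$, obtaining measures $\mu_{\nu,z}$ and errors $\mathcal E_\nu(z)$. Place $\mu_{\nu,z}$ on the line $\{\xi_{T(\nu)}(y)\}\times\R$, and sum over the nodes of all cells containing $z$. This measure, times a power of $\log N$, is the required majorant. The integral of its mass is $\lessapprox1$, and the error $(\sum_\nu\mathcal E_\nu^2)^{1/2}$ has $L^2$ norm $\lessapprox N^{-20}$.
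\end{proof}

\subsection{Estimates for critical tubes}
Call $T\in\cT(z,k,l)$ \emph{active at $(z,P)$} if \eqref{good} holds for its strip and $|X[T](z,P)|>W^{-1}$. By \eqref{count}, the inactive tubes typically contribute at most $K^2/W$ to \eqref{decomp}, which is negligible. The next lemma locates both frequencies of an active tube.

\begin{lem}\label{locate}
Let $T$ be a tube of $f_j$, admissible at $(k,l)$, with box $I\times J$.
\begin{enumerate}
\item[(a)] If $T$ is active at $(z,P)$, then $|2^{-k}\gamma_ju-\xi_T(y)|\lesssim W^22^{-k}$.
\item[(b)] For each $y\in J$ and each dyadic $I'\subset I$ of length $W^{20}2^k$, there is a set $\Xi\subset\R$ of at most $W^5$ points with the following property. If $x\in I'$ and $T$ is active at $(z,P)$, then $\dist(2^{-l}\delta_jv-\sigma_Tx,\Xi)\le2^{-l}$.
\end{enumerate}
\end{lem}
\begin{proof}
By (R2), an active tube contains a point $(\xi,y')$ with $\xi\in\omega_{k,u}$ and $|y-y'|\le W2^l$. Now (a) follows from \eqref{thin} and $\kappa_T\le W$.

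For (b) we may assume \eqref{good}. Fix $x_0\in I'$. By \eqref{thin} and \eqref{param},
\[
 e(\xi x)=e(\xi x_0)\,e\big(\xi_T(y')(x-x_0)\big)+O(W^{-30})\qquad\text{for }(\xi,y')\in T,\ x\in I' .
\]
By (R3) it follows that
\[
 |X[T](z,P)|=\big|H_u\big(2^{-l}\delta_jv-\sigma_T(x-x_0)\big)\big|+O(W^{-2}),
\]
where the function
\[
 H_u(\eta):=\int\sum_{\xi:\,(\xi,y')\in T}g(\xi,y')\widehat{\varphi_{k,u}}(\xi)e(\xi x_0)\,
 2^{-l}\psi(2^{-l}(y-y'))e(-\eta y')dy'
\]
does not depend on $x$. By \eqref{bessel} and \eqref{good}, the sum of $|H_u|^2$ over any $2^{-l}$-separated set is $O(M)$. Hence the set where $|H_u|\ge1/(2W)$ lies within $2^{-l}$ of $O(MW^2)$ points. Collect these points for the $O(W^2)$ values of $u$ allowed by (a), and translate them by $-\sigma_Tx_0$.
\end{proof}

Let $\cD_j(z)$ be the set of all $P$ such that some critical tube of $f_j$ is active at $(z,P)$.

\begin{lem}\label{position}
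Typically the following statements hold for each $j$.
\begin{enumerate}
\item[(a)] Two elements of $\cD_j(z)$ with the same $(k,u)$ have the same $l$. Two elements with the same $(l,v)$ have the same $k$.
\item[(b)] If $P\in\cD_j(z)$ and $i\ne j$, then every tube $T'$ of $f_i$ that is active at $(z,P)$ has $\kappa_{T'}>W^{-2}$.
\item[(c)] If moreover $\Gamma_1\ne\Gamma_2$, then no tube of $f_i$ is active at $(z,P)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T$ be a tube of $f_j$, critical at $(k,l)$. Let $T'$ be a tube of $f_i$, admissible at $(k',l')$, where $i=j$ is allowed. Fix a small constant $c_0>0$ depending on the lines. Consider the points $z\in B_T\cap B_{T'}$ at which $T$ is active for some $(k,u,l,v)$, $T'$ is active for some $(k',u',l',v')$, and one of the following holds:
\begin{enumerate}
\item[(A)] $(k,u)=(k',u')$, $l\le l'$ and $|\sigma_T/\gamma_j-\sigma_{T'}/\gamma_i|\ge c_0|\sigma_T|$;
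\item[(B)] $(l,v)=(l',v')$, $k\le k'$ and $|\sigma_T/\delta_j-\sigma_{T'}/\delta_i|\ge c_0|\sigma_T|$.
\end{enumerate}
We claim that these points form a proportion $O(W^{-9})$ of the dyadic rectangle $B_T\cap B_{T'}$. Recall that $|\sigma_T|>W^{-1}2^{-k-l}$.

In case (A), Lemma \ref{locate}(a) gives $|\xi_T(y)/\gamma_j-\xi_{T'}(y)/\gamma_i|\lesssim W^22^{-k}$. So $y$ lies in an interval of length $O(W^32^l)$, while the rectangle has height at least $2^{l+L}$.

In case (B), the base of the rectangle is a union of dyadic intervals $I'$ of length $W^{20}2^k$. Fix $y$ and $I'$. Apply Lemma \ref{locate}(b) to $T$ on $I'$, and to $T'$ on the dyadic interval of length $W^{20}2^{k'}$ that contains $I'$. Eliminating $v$, we find that $(\sigma_T/\delta_j-\sigma_{T'}/\delta_i)x$ lies within $O(2^{-l})$ of a fixed set of at most $W^{10}$ points. Such $x$ have measure $O(W^{11}2^k)=O(W^{-9}|I'|)$. This proves the claim.

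By \eqref{count}, the union of these sets over all tubes and scales has measure $O(N^4K^5W^{-9})$. Thus typically neither (A) nor (B) occurs.

If (a) fails, order the two elements so that $k\le k'$ and $l\le l'$. Then $k'+l'\ge k+l+L$, so the two critical tubes satisfy $|\sigma_{T'}|\le W^22^{-L}|\sigma_T|$, and (A) or (B) occurs. If (b) fails, then $|\sigma_{T'}|\le|\sigma_T|/W$, and (A) occurs. Finally, if $\Gamma_1\ne\Gamma_2$ and $i\neq j$, the linear map
\[
 (\sigma,\sigma')\mapsto(\sigma/\gamma_j-\sigma'/\gamma_i,\ \sigma/\delta_j-\sigma'/\delta_i)
\]
is invertible by \eqref{det}. One of the two slope conditions therefore always holds, which proves (c).
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Proposition \ref{core}]
Write $X_j(P):=f_j*\Phi^j_P(z)$. By the strong maximal theorem and \eqref{bessel}, typically
\[
 \sup_P|X_j(P)|\le1,\qquad\sum_P|X_j(P)|^2\le N^2 .
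\]
The indices with $\min_j|X_j(P)|\le N^{-5}$ then contribute $O(N^{-3}\|c\|_\Gamma)$ to $\cS(z)$. We restrict all sums to the other indices. For these, a negligible term in an upper bound for $|X_j(P)|$ can be absorbed into the left side.

If $P$ lies in none of the sets $\cD_j(z)$, all critical tubes are inactive. By \eqref{decomp} and Lemma \ref{flat},
\[
 |X_j(P)|\lesssim\mu_{j,z}(\omega^j_{k,u}\times\varpi^j_{l,v})^{1/2},\qquad\|\mu_{j,z}\|\lesssim1\qquad(j=1,2,3).
\]
By Lemma \ref{three}, these indices contribute $O(\|c\|_\Gamma)$.

For the indices in $\cD_j(z)$ we use $|X_j|\le1$ and Cauchy--Schwarz. It remains to show that typically
\begin{equation}\label{last}
 \sum_{P\in\cD_j(z)}|c_{k,l}||X_i(P)|^2\lesssim\|c\|_\Gamma\qquad(i\ne j).
\end{equation}
Decompose $X_i$ by \eqref{decomp}. By Lemma \ref{position}(a), on $\cD_j(z)$ the scale $l$ is a function $l(k,u)$. The term of type H therefore contributes at most a constant times
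\[
 \|c\|_\Gamma\sum_{k,u}\sum_v\mu_{z,k,u}(\varpi^i_{l(k,u),v})
 \lesssim\|c\|_\Gamma\sum_{k,u}\|\mu_{z,k,u}\|\lesssim\|c\|_\Gamma .
\]
The term of type V is treated in the same way. If $\Gamma_1\ne\Gamma_2$, the tubes are inactive by Lemma \ref{position}(c), and \eqref{last} is proved.

If $\Gamma_1=\Gamma_2$, then by Lemma \ref{position}(b) we are left with the sum $X'(z,P)$ over the tubes of $f_i$ in $\cT(z,k,l)$ with $\kappa_T>W^{-2}$. For each box, use \eqref{bessel} in $y$ and Parseval's identity in $x$. This gives
\[
 \int\sum_{u,v}|X'(z,P)|^2dz\lessapprox\sum_{T:\ W^{-2}<2^{k+l}|\sigma_T|\le W}\|f_i[T]\|_2^2 .
\]
A given tube appears on the right for only $O(\log W)$ values of $k+l$. By \eqref{energy} and the definition of $\|c\|_\Gamma$ for equal lines, $\int\sum_P|c_{k,l}||X'(z,P)|^2dz\lessapprox\|c\|_\Gamma$. Chebyshev's inequality completes the proof of \eqref{last}.
\end{proof}

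By Section 2, the upper bound in \eqref{finite} follows.

For the lower bound, write $\Gamma_1=\{\xi_1=a\xi_2\}$ and $\Gamma_2=\{\eta_1=b\eta_2\}$. Choose Schwartz functions $\phi_1,\phi_2$ such that
\[
 m_{k,l}:=\hat\phi_1(2^k(\xi_1-a\xi_2))\,\hat\phi_2(2^l(\eta_1-b\eta_2))
\]
is a piece of scale $(k,l)$ and $\beta_0:=\int\hat\phi_1(-t)\phi_2(t)dt\ne0$. This is possible because a non-zero band-limited function $\phi_2$ vanishes on no interval. We have
\[
 T_{m_{k,l}}(f_1,f_2)(z)=\int f_1(x-2^ks,y-2^lt)f_2(x+2^kas,y+2^lbt)\phi_1(s)\phi_2(t)\,dsdt .
\]
Suppose that a finite linear combination $T$ of these operators satisfies $T(f_1,f_2)=\lambda f_1f_2$ for two unimodular functions. Then $\|T\|\ge|\lambda|$: the kernel is integrable, so it suffices to restrict $f_1$ and $f_2$ to large squares.

Using one piece and two characters, we get $\mathbf C(c)\gtrsim\sup|c_{k,l}|$. If $a=b$, use the chirps in \eqref{chirp} with $\lambda_1=a\lambda_2$ and $a(1+a)\lambda_2=2^{-n}$. Then $T_{m_{k,l}}(f_1,f_2)=\beta_0f_1f_2$ whenever $k+l=n$. Multiply finitely many of these pieces by suitable unimodular constants, and set all other pieces equal to zero. This gives $\mathbf C(c)\ge|\beta_0|\sum_{k+l=n}|c_{k,l}|$. The lower bounds in \eqref{finite} and \eqref{infinite} are proved.

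For the upper bound in \eqref{infinite}, split $\Z^2$ into the sets where $2^i\le\log_2(2+|k|+|l|)<2^{i+1}$, $i\ge0$. The $i$th set has $\exp(O(2^i))$ elements. By \eqref{finite}, it contributes $O(2^{-i})$ times the right side of \eqref{infinite}. The partial sums of the symbol converge boundedly, so we may sum over $i$. Theorem \ref{main1} is proved.

\section{Proof of Theorem \ref{main2}}

(i) Let $\zeta$ be an even Schwartz function whose Fourier transform has compact support and equals $1$ near the origin. Put $\zeta_r:=r^{-1}\zeta(\cdot/r)$. The function $(p.v.\frac1s)*\zeta_r-\frac1s1_{|s|>r}$ is integrable, with norm independent of $r$. Hence
\[
 \frac1s1_{r_i<|s|<R_i}=\Theta_i(s)+E_i(s),\qquad\|E_i\|_1\lesssim1\qquad(i=1,2),
\]
where $\Theta_i:=(p.v.\frac1s)*(\zeta_{r_i}-\zeta_{R_i})$. The function $\hat\Theta_i$ satisfies the Mikhlin estimates uniformly and is supported on $O(\log(2R_i/r_i))$ dyadic scales.

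The kernel $\Theta_1(s)\Theta_2(t)$ gives the symbol $\hat\Theta_1(\xi_1-a\xi_2)\hat\Theta_2(\eta_1-b\eta_2)$. This is a sum of $O(\log(2R_1/r_1)\log(2R_2/r_2))$ pieces with bounded coefficients, and its two singular lines are different. So \eqref{finite} gives the stated bound for this term.

The kernel $E_1(s)\Theta_2(t)$ gives an operator of norm $O(1)$. To see this, use Minkowski's inequality in $s$, Theorem \ref{LT} in $y$, and H\"older's inequality in $x$. The kernel $\Theta_1(s)E_2(t)$ is symmetric, and $E_1(s)E_2(t)$ needs only the inequalities of Minkowski and H\"older.

(ii) Normalize $\|f_j\|_{p_j}=1$. Apply \eqref{finite} to a sequence $c$ with $n$ unimodular entries. It shows that any $n$ of the numbers $|\int T_{m_{k,l}}(f_1,f_2)f_3|$ have sum $O(\log^{C_0}2n)$. The $n$th largest of them is therefore $O(n^{-1}\log^{C_0}2n)$, and this sequence lies in $\ell^q$ for every $q>1$.

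(iii) A dyadic partition of unity in $d_1$ and $d_2$ writes $m=\sum c_{k,l}m_{k,l}$ with $|c_{k,l}|\lesssim\log^{-C_0-1}(2+|k|+|l|)$. Now apply \eqref{infinite}. Theorem \ref{main2} is proved.

\begin{thebibliography}{99}
\bibitem{BM} C. Benea and C. Muscalu, \emph{Multiple vector-valued inequalities via the helicoidal method}, Anal. PDE 9 (2016), 1931--1988.
\bibitem{B} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989), 5--45.
\bibitem{CF} S.-Y. A. Chang and R. Fefferman, \emph{A continuous version of duality of $H^1$ with BMO on the bidisc}, Ann. of Math. 112 (1980), 179--201.
\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.
\bibitem{DL} W. Dai and G. Lu, \emph{$L^p$ estimates for bilinear and multiparameter Hilbert transforms}, Anal. PDE 8 (2015), 675--712; arXiv:1403.0624.
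\bibitem{DT} C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. 132 (2010), 201--256.
\bibitem{DKT} P. Durcik, V. Kova\v{c} and C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. 139 (2019), 67--82.
\bibitem{F} C. Fefferman, \emph{On the divergence of multiple Fourier series}, Bull. Amer. Math. Soc. 77 (1971), 191--195.
\bibitem{GN} J. Gilbert and A. Nahmod, \emph{Bilinear operators with non-smooth symbol, I}, J. Fourier Anal. Appl. 7 (2001), 435--467.
\bibitem{G} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem for arithmetic progressions of length four}, Geom. Funct. Anal. 8 (1998), 529--551.
\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997), 693--724.
\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999), 475--496.
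\bibitem{MPTT} C. Muscalu, J. Pipher, T. Tao and C. Thiele, \emph{Bi-parameter paraproducts}, Acta Math. 193 (2004), 269--296.
\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. 15 (2002), 469--496.
\bibitem{O1} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint (2026), github.com/openai/math.
\bibitem{O2} OpenAI, \emph{An $L^3$ bound for the trilinear Hilbert transform}, preprint (2026), github.com/openai/math.
\bibitem{Sa} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012), 627--655.
\bibitem{Si} P. Silva, \emph{Vector-valued inequalities for families of bilinear Hilbert transforms and applications to bi-parameter problems}, J. Lond. Math. Soc. 90 (2014), 695--724.
\bibitem{T} T. Tao, \emph{Cancellation for the multilinear Hilbert transform}, Collect. Math. 67 (2016), 191--206.
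\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{Z} P. Zorin-Kranich, \emph{Cancellation for the simplex Hilbert transform}, Math. Res. Lett. 24 (2017), 581--592.
\end{thebibliography}

\end{document}
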